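\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Deciding Rogers--Ramanujan Type Identities]{A Decision Procedure for Identities\\ of Rogers--Ramanujan Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We give an algorithm that decides whether a polynomial identity among one-fold series of Rogers--Ramanujan type and infinite products is true. The identity need not contain a free parameter, and the series need not be modular. The proof combines a Sturm type bound for holomorphic quantum modular forms with a theorem showing that every true identity is within reach of that bound.
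\end{abstract}

\maketitle

\section{Introduction}
\label{secIntro}

Much of the theory of partition identities has grown out of the following theorem of Rogers, Ramanujan and Schur.

\begin{theorem}[the first Rogers--Ramanujan identity]
\label{thRR}
For $|q|<1$,
\[
 \sum_{n\geq0}\frac{q^{n^2}}{(1-q)(1-q^2)\cdots(1-q^n)}
 =\prod_{n\geq0}\frac1{(1-q^{5n+1})(1-q^{5n+4})}.
\]
\end{theorem}

Gordon \cite{Gordon} extended its combinatorial form to all odd moduli, and Bressoud \cite{Bressoud} to even moduli. Slater \cite{Slater} listed 130 analytic identities of the same kind. Kur\c{s}ung\"oz \cite{Kursungoz} placed the theorems of Gordon and Bressoud, with their overpartition analogues, in one family governed by a congruence modulo $d$.

His proof has two stages. He first constructs a series from the recurrences of the partition counters, by a method that he proposes for automation. He then identifies the series with a combination of infinite products. This second stage succeeds when the series fits Jacobi's triple product identity, and he points out that the construction gives no guarantee that it will.

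Parts of the first stage are algorithmic in great generality: $q$-difference equations can be computed for Andrews' linked partition ideals \cite{Andrews} and for the regularly linked sets of Takigiku and Tsuchioka \cite{TT}. For the second stage we know of no earlier method that is certain to terminate. The Wilf--Zeilberger method \cite{WZ} and its nonterminating form \cite{CHM} need a free parameter, and Theorem \ref{thRR} has none. Computer proofs therefore start from a finite form of the identity, which has to be supplied or guessed \cite{Paule,Sills}. Sturm's bound \cite{Sturm} needs both sides to be known to be modular, and for a sum this is usually the whole difficulty. Bartholdi \cite{Bartholdi} has recently given certificates for identities between regular classes of partitions, but his searches for them need not succeed.

We show that the second stage is decidable for one-fold series (Theorem \ref{thMain}). One algorithm proves or refutes any polynomial identity among such series and infinite products. This covers identities of Slater's kind, identities for mock and false theta functions, and any proposed evaluation of the series in \cite{Kursungoz}. General multiple sums are not covered.

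The series are not modular in general, but each is built from the entries of a matrix $U(\tau)$ for which $U(\gamma\tau)U(\tau)^{-1}$ continues analytically across a real half-line. This phenomenon is the holomorphic quantum modularity of Garoufalidis and Zagier \cite{GZ}. It is explained by the factorization of integrals of Faddeev's quantum dilogarithm \cite{Faddeev,BDP,GK}, and Garoufalidis and Wheeler \cite{GW} established it for the generalized $q$-hypergeometric equation. We prove the version that we need by the same method. Our main new steps are two lemmas. The first says that the vanishing of a \emph{block} of such a matrix follows from finitely many coefficients. The second says that every true identity comes from a vanishing block. The first plays analytic continuation against integrality, in the tradition of Borel and Dwork \cite{Dwork} and of the recent work \cite{BC,CDT}.

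Section \ref{secPrelim} contains the definitions and the results that we quote. Section \ref{secMain} contains the proofs. Section \ref{secFuture} describes consequences, limitations and open problems.

\section{Preliminaries}
\label{secPrelim}

Let $\HH$ be the upper half-plane and $\tau\in\HH$. We write $e(u)=e^{2\pi iu}$, $q^\alpha=e(\alpha\tau)$, and
\[
 (z;q)_n=\prod_{0\leq j<n}(1-zq^j),\qquad
 \theta(z)=(z;q)_\infty(q/z;q)_\infty ,\qquad
 \eta=q^{1/24}(q;q)_\infty .
\]
Thus $\theta(qz)=-z^{-1}\theta(z)$. Let $\KK$ be the field generated by all roots of unity. A \emph{monomial} is an expression $e(\beta)q^\alpha$ with $\alpha$ and $\beta$ rational.

\begin{defn}
\label{defSum}
A single sum is a series
\begin{equation}
\label{eqSum}
 f=\sum_{n\geq0}c^nq^{\kappa\binom n2}\,
 \frac{(a_1;q)_n\cdots(a_r;q)_n}{(b_1;q)_n\cdots(b_s;q)_n},
\end{equation}
where $\kappa$ is a positive integer, $c$, $a_i$, $b_j$ are monomials, and no denominator vanishes.
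\end{defn}

The symbols $(a;q^k)_n$ and $(a;q)_{kn}$ are products of symbols $(a';q)_n$ with monomials $a'$, so they may be used as well. The infinite product $(a;q)_\infty$ is a single sum, by Euler's formula $\sum_n(-a)^nq^{\binom n2}/(q;q)_n$. Three further examples are
\[
 \sum_{n\geq0}\frac{q^{n^2}}{(q;q)_n},\qquad
 \sum_{n\geq0}\frac{q^{n^2}}{(-q;q)_n^2},\qquad
 \sum_{n\geq0}\frac{q^{n^2}}{(q^4;q^4)_n}.
\]
For these, $\kappa+r-s$ is positive, zero and negative, respectively. The three signs will need slightly different treatment.

\begin{defn}
An integral series of level $M$ is a Laurent series $f$ in $t=q^{1/M}$ with the following properties. Its coefficients lie in one cyclotomic field and have bounded denominators. All its Galois conjugates converge for $0<|t|<1$. Finally, $\log|f|=O(1/(1-|t|))$ from above as $|t|\to1$.
\end{defn}

Let $\mathcal F_M$ be the ring of modular functions for the principal congruence subgroup $\Gamma(M)$ that are holomorphic on $\HH$ and have coefficients in $\KK$. We use three standard facts (see \cite{Shimura}). The elements of $\mathcal F_M$ are integral series. They can be listed effectively. Every meromorphic modular function for $\Gamma(M)$ is a quotient of two $\CC$-linear combinations of them.

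A meromorphic function on $\HH$ \emph{continues across} a real point if it extends meromorphically to a disc about that point.

\begin{prop}[Borel--Dwork]
\label{propDwork}
A quotient of two integral series that continues across every real point is a rational function of $t$ with coefficients in $\KK$.
\end{prop}

\begin{proof}
Dwork's criterion \cite{Dwork} says that a series over a number field is rational if its coefficients are integral outside a finite set of places, and the product of its radii of meromorphy at these places, the infinite ones included, exceeds $1$. Here every radius is at least $1$, and one of them is larger.
\end{proof}

\begin{defn}
\label{defQM}
A square matrix $U(\tau)$ of integral series of level $M$, with $\det U\neq0$, is quantum modular if for every $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma(M)$ the matrix
\[
 W_\gamma(\tau)=U(\gamma\tau)U(\tau)^{-1}
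\]
continues across every real $x$ with $cx+d>0$.
\end{defn}

We call $U$ \emph{effective} if two things can be computed. The first is the coefficients of its entries, with a common denominator and with bounds for all conjugate series on circles $|t|=\rho<1$. The second is the continuation of $W_\gamma$ across the positive axis for $\gamma\tau=\tau/(M\tau+1)$, given locally as a quotient of computable holomorphic functions.

Effective quantum modular matrices remain so when $M$ is replaced by a multiple. They are closed under direct sums and Kronecker products. They are also closed under $U\mapsto RUG$, where $R$ has entries in $\KK[t^{\pm1}]$, $G$ has entries in $\mathcal F_M$, and both determinants are nonzero.

\begin{defn}
$\mathcal E$ is the set of series $\mathbf rU\mathbf g$, where $U$ is effective and quantum modular of some level $M$, $\mathbf r$ is a row over $\KK[t^{\pm1}]$, and $\mathbf g$ is a column over $\mathcal F_M$.
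\end{defn}

By the closure properties, $\mathcal E$ is a ring. It contains $\eta^{2}$ and $\eta^{-2}$, because $\eta(\gamma\tau)^2=(c\tau+d)\eta(\tau)^2$ for $\gamma\in\Gamma(12)$.

The last result that we quote concerns Faddeev's quantum dilogarithm; see \cite{Faddeev} and \cite[Appendix A]{AK}.

\begin{prop}
\label{propFaddeev}
The function
\[
 S(u;\tau)=\frac{(e(u);q)_\infty}{\bigl(e((u-1)/\tau);e(-1/\tau)\bigr)_\infty}
\]
extends meromorphically to $u\in\CC$, $\tau\in\CC\setminus(-\infty,0]$. Its zeros are $u=-j-k\tau$ and its poles are $u=(j+1)+(k+1)\tau$, for integers $j,k\geq0$. We have
\[
 S(u;\tau)\,S(1+\tau-u;\tau)=\exp\bigl(-\pi iu^2/\tau+\alpha(\tau)u+\beta(\tau)\bigr)
\]
with holomorphic $\alpha$ and $\beta$. Moreover $S(u;\tau)\to1$ as $u\to\infty$ with $\pi/8\leq\arg u\leq7\pi/8$, uniformly for $\tau$ near any given positive number.
\end{prop}

Faddeev's integral formula for $\log S$ and the functional equations of $S$ make this function computable and the last estimate effective.

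\section{Main Results}
\label{secMain}

We begin with the analogue of Sturm's bound.

\begin{lemma}
\label{lemmaSturm}
Let $U=\left(\begin{smallmatrix}A&B\\Z&D\end{smallmatrix}\right)$ be effective and quantum modular, where $A$ is square and $\det A\neq0$. One can compute an integer $N_0$ such that $Z=O(t^{N_0})$ implies $Z=0$.
\end{lemma}

\begin{proof}
We may assume that $M\geq2$. Suppose that $Z\neq0$, and that the least order in $t$ of an entry of $Z$ is $N\geq0$. We shall bound $N$. The letters $C$ and $c$ denote positive constants that can be computed without knowing $N$. By Schwarz's lemma, $|Z|\leq Ce^{-cN}$ on any given compact subset of $\HH$.

Let $\gamma\tau=\tau/(M\tau+1)$, and let $\Omega$ be the closed rectangle $1\leq\re\tau\leq3M$, $0\leq\im\tau\leq2$. Choose a nonzero polynomial $\delta(\tau)$ such that $\delta W_\gamma$ is holomorphic on a neighborhood of $\Omega$. If $(X,Y)$ is the lower block row of $\delta W_\gamma$, then
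\begin{equation}
\label{eqBlock}
 \delta(\tau)Z(\gamma\tau)=X(\tau)A(\tau)+Y(\tau)Z(\tau).
\end{equation}
On a closed disc in $\Omega\cap\HH$ where $A$ is invertible, this gives $|X|\leq Ce^{-cN}$. Since $X$ is holomorphic on a neighborhood of $\Omega$, the two-constants theorem gives
\begin{equation}
\label{eqXsmall}
 |X|\leq Ce^{-c_0N}\quad\text{on all of }\Omega,
\end{equation}
with one exponent $c_0>0$ that is valid down to the real axis. Let $\Delta$ and $\Delta'$ be the closed discs with center $2+i$ and radii $1/2$ and $3/4$. Decrease $c_0$ so that $|Z|\leq Ce^{-c_0N}$ on $\Delta'$. From now on $c_0$ is fixed.

For $j=1,2$, the map $\gamma_j\tau=\gamma\tau+jM$ sends $\Omega$ injectively into the part of $\Omega$ where $|\tau-jM-1/M|\leq1/(M^2+M)$. Also $Z(\gamma_j\tau)=Z(\gamma\tau)$. Let $w$ be a composite of $\ell$ such maps. By \eqref{eqBlock}, \eqref{eqXsmall} and induction on $\ell$,
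\[
 |\delta_w(\tau)Z(w\tau)|\leq C_we^{-c_0N}\quad\text{on }\Delta',
\]
where $\delta_w$ is a product of functions $\delta(w'\tau)$. Apply the maximum principle on a circle between $\Delta$ and $\Delta'$ that avoids the zeros of $\delta_w$. With a new $C_w$ we obtain
\begin{equation}
\label{eqZsmall}
 |Z|\leq C_we^{-c_0N}\quad\text{on }w\Delta .
\end{equation}

Consider the $2^{\ell-1}$ composites in which $\gamma_1$ is applied last. Their discs $w\Delta$ are disjoint, even modulo $M$. Each has radius half the height of its center, because $w$ is a hyperbolic isometry. These heights lie between $C^{-\ell}$ and $1$, with $C$ independent of $\ell$. Hence, for some $y>0$, at least $\nu\geq2^\ell/(C\ell)$ of the centers have heights in $[y,3y/2]$. Each of these $\nu$ discs meets the line $\im\tau=y$ in a segment of length at least $y/2$. Fix $\ell$ so large that $c_0\nu\geq8\pi$.

Let $f=f_Nt^N+\cdots$ be an entry of $Z$ with $f_N\neq0$. Jensen's inequality and \eqref{eqZsmall} give
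\[
 \log|f_N|-\frac{2\pi Ny}M\leq\frac1M\int_0^M\log|f(x+iy)|\,dx
 \leq C-\frac{c_0N\nu y}{2M}.
\]
So $|f_N|\leq Ce^{-2\pi Ny/M}$. On the other hand, a fixed multiple of $f_N$ is a nonzero algebraic integer, and by Cauchy's estimate each conjugate of $f_N$ is at most $C_\rho\rho^{-N}$ in modulus, for any $\rho<1$. Taking the norm, with $\rho$ close to $1$, gives $|f_N|\geq C^{-1}e^{-\pi Ny/M}$. The two inequalities bound $N$.
\end{proof}

The next lemma shows that every relation is of the kind just treated.

\begin{lemma}
\label{lemmaComplete}
Let $U$ be quantum modular of level $M$. Let $\mathbf r$ be a nonzero row over $\KK[t^{\pm1}]$ and $\mathbf g$ a nonzero column over $\mathcal F_M$, with $\mathbf rU\mathbf g=0$. Then there are square matrices $R$ over $\KK[t^{\pm1}]$ and $G$ over $\mathcal F_M$, with nonzero determinants, such that $\mathbf r$ is the last row of $R$, $\mathbf g$ is the first column of $G$, and
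\[
 RUG=\begin{pmatrix}A&B\\0&D\end{pmatrix}
\]
with nonempty square blocks $A$ and $D$.
\end{lemma}

\begin{proof}
Let $U$ have size $n$. Let the columns of $G_0$ be a maximal independent set of solutions $\mathbf g'\in\mathcal F_M^n$ of $\mathbf rU\mathbf g'=0$, the first being $\mathbf g$.

Let $\mathcal L$ be the field of meromorphic functions on $\HH$ that continue across all sufficiently large real points. The rows over $\mathcal L$ that annihilate $UG_0$ form a vector space, which contains $\mathbf r$. Let $R_0$ be its basis in reduced echelon form, and let $k$ be the number of rows of $R_0$. The space is stable under $\tau\mapsto\tau+M$, and the echelon basis is unique. So $R_0$ has period $M$, and therefore continues across every real point.

\emph{The row space of $R_0U$ is invariant under $\Gamma(M)$.} If $\gamma\in\Gamma(M)$ has $c>0$, then $R_0(\gamma\tau)W_\gamma(\tau)$ has entries in $\mathcal L$ and annihilates $UG_0$. Hence
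\begin{equation}
\label{eqInvariant}
 R_0(\gamma\tau)U(\gamma\tau)=A_\gamma(\tau)R_0(\tau)U(\tau)
\end{equation}
for some $A_\gamma$, which is invertible because both sides have rank $k$. The same follows for $c<0$ by inverting $\gamma$, and for $c=0$ by periodicity. As $R_0$ is in reduced echelon form, $A_\gamma$ is a submatrix of $R_0(\gamma\tau)W_\gamma(\tau)$. It therefore continues across every $x$ with $cx+d>0$.

\emph{This row space is meromorphic at the cusps.} Every cusp of $\Gamma(M)$ is represented by a rational number $x=\sigma\infty$, with $\sigma\in SL_2(\ZZ)$. Let $s(v)$ be the vector of maximal minors of $R_0U$ at $\tau=\sigma v$. The element $\gamma=\sigma\left(\begin{smallmatrix}1&M\\0&1\end{smallmatrix}\right)\sigma^{-1}$ of $\Gamma(M)$ fixes $x$ and has $cx+d=1$. By \eqref{eqInvariant},
\[
 s(v+M)=b(v)s(v),
\]
where $b(v)=\det A_\gamma(\sigma v)$ is meromorphic at $v=\infty$.

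Now $R_0$ is meromorphic at $x$, and the entries of $U$ are integral series. So $s$ is holomorphic for large $\im v$, and is $O(e^{C\im v})$ on the strip $0\leq\re v\leq M$. Write
\[
 b(v)=(v/M)^\nu e^{\lambda M}(1+M/v)^\mu\,b_1(v),\qquad b_1(v)=1+O(v^{-2}),
\]
with $\nu\in\ZZ$ and $\lambda,\mu\in\CC$. With Euler's gamma function, put
\[
 \chi(v)=\Gamma(v/M)^\nu e^{\lambda v}v^\mu\prod_{j\geq0}b_1(v+jM)^{-1}.
\]
Then $\chi(v+M)=b(v)\chi(v)$, and $1/\chi$ is holomorphic and $O(e^{C\im v})$ high in the strip. Thus $s/\chi$ is periodic, holomorphic and of at most exponential growth. It is meromorphic in $e(v/M)$ at $0$, and so are the ratios of the coordinates of $s$.

\emph{The ranks of $R_0$ and $G_0$ add up to $n$.} By the two preceding steps, the row space of $R_0U$ is defined over the field of modular functions for $\Gamma(M)$. Its annihilator, of dimension $n-k$, is therefore spanned by columns $\sum_ic_i\mathbf g_i$, with $\mathbf g_i\in\mathcal F_M^n$ and complex numbers $c_i$ that are linearly independent over $\KK$. Since $\mathbf r$ lies in the row space of $R_0$, we have $\sum_ic_i\,\mathbf rU\mathbf g_i=0$. Comparing coefficients gives $\mathbf rU\mathbf g_i=0$ for every $i$. So each $\mathbf g_i$ lies in the span of $G_0$, and $G_0$ has rank $n-k$.

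It follows that $R_0$ is the echelon basis of the whole left kernel of $UG_0$. Its entries are thus quotients of integral series, and they are rational by Proposition \ref{propDwork}. Choose a basis of the row space of $R_0$ over $\KK[t^{\pm1}]$ that ends with $\mathbf r$, and complete it by further rows on top to form $R$. Complete $G_0$ by further columns to form $G$.
\end{proof}

\begin{cor}
\label{corZero}
There is an algorithm that decides whether a given element $\mathbf rU\mathbf g$ of $\mathcal E$ is zero.
\end{cor}

\begin{proof}
We may assume that $\mathbf r$ and $\mathbf g$ are nonzero. Run two searches in parallel. The first computes the coefficients of $\mathbf rU\mathbf g$ and stops at a nonzero one. The second runs through all $R$ with last row $\mathbf r$, all $G$ with first column $\mathbf g$, and all divisions of $RUG$ into blocks $\left(\begin{smallmatrix}A&B\\Z&D\end{smallmatrix}\right)$. Once nonzero coefficients of $\det R$, $\det G$ and $\det A$ have been found for a candidate, it computes the bound $N_0$ of Lemma \ref{lemmaSturm}, and stops if $Z=O(t^{N_0})$. In that case $Z=0$, and $\mathbf rU\mathbf g$ is an entry of $Z$. If $\mathbf rU\mathbf g\neq0$, the first search stops. Otherwise the second one does, by Lemma \ref{lemmaComplete}.
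\end{proof}

It remains to connect single sums with $\mathcal E$. Let $\Lambda=\ZZ\tau+\ZZ$ and $E=\CC/\Lambda$. We label torsion points of $E$ by their rational coordinates, so that they move with $\tau$. Fix a positive integer $m$ and two divisors $D_+$, $D_-$ supported on the $m$-torsion subgroup $E[m]$, with coefficients between $-m$ and $m$. Put
\[
 \kappa_\pm=-\deg D_\pm,\qquad \epsilon=1/(2m),
\]
and assume that $\kappa_+>0$.

For a primitive vector $v\in\Lambda$, choose a basis $(v_1,v)$ with $\im(v_1/v)>0$. Put $z=e(u/v)$ and $q_v=e(v_1/v)$. The \emph{height} $h(u)$ is defined by $u\in h(u)v_1+\mathbb Rv$. A \emph{node} is a point $a$ of $\frac1m\Lambda/\ZZ v$, and $z_a=e(a/v)$. Each node lies over a point of $E[m]$, so $D_\pm(a)$ makes sense. Let
\[
 \Psi_v=\prod_{h(a)>0}(1-z_a/z)^{D_+(a)}\prod_{h(a)<0}(1-z/z_a)^{D_-(a)}.
\]
A \emph{multiplier} is a Laurent polynomial in $z$ and $q_v^{1/m}$ over $\KK$, divided by finitely many factors $1-z/z_a$.

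\begin{defn}
Let $p$ be a multiplier. The function $F=p\Psi_v$ is admissible if its order is at least $-m$ at every node, and at least $D_-(a)$ at every node with $h(a)<0$.

The function $F^*=p/\Psi_v$ is coadmissible if its order is at least $-m$ at every node, at least $-D_+(a)$ when $h(a)>0$, and, in case $\kappa_->0$, at least $-D_-(a)$ when $h(a)\leq-1$.
\end{defn}

Let $\Theta_\pm=\prod_{P\in E[m]}\theta(z/z_P)^{D_\pm(P)}$, in base $q_v$, with one node chosen over each $P$. Then $\Theta_\pm(q_vz)/\Theta_\pm(z)$ is a constant times $z^{\kappa_\pm}$. The function $\Psi_v/\Theta_+$ is meromorphic at $z=0$, and $\Psi_v/\Theta_-$ is meromorphic at $z=\infty$. Away from the nodes we therefore have
\begin{equation}
\label{eqDecay}
 |F|\leq|q_v|^{\kappa_\pm h^2/2+O(h)},\qquad
 |F^*|\leq|q_v|^{-\kappa_\pm h^2/2+O(h)}\qquad(h\to\pm\infty).
\end{equation}

Let $\mathcal J$ be the space of families $\xi=(\xi_P)_{P\in E[m]}$ of truncated Laurent expansions
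\[
 \xi_P=\sum_{-m\leq j<m}\xi_{P,j}(u-P)^j .
\]
For admissible $F$, let $\xi(F)_P$ be the sum of the expansions of $F$ at all nodes over $P$ of height $\geq0$. The sum converges by \eqref{eqDecay}. We now define a space $\mathcal B$ that does not depend on $v$, vectors $U_v(F)\in\mathcal B$, and linear forms $V_v(F^*)$ on $\mathcal B$.

\emph{Case $\kappa_-\leq0$.} Let $\mathcal B=\mathcal J$, and
\[
 U_v(F)=\xi(F),\qquad
 V_v(F^*)(\xi)=2\pi i\sum_{h(a)\leq0}\Res_a\,\xi F^*\,du .
\]
The last sum converges if $\kappa_-<0$. If $\kappa_-=0$, it converges once $F^*$ is replaced by $z^{-k}F^*$ with $k$ large, and we use only such functions.

\emph{Case $\kappa_->0$.} Let $\mathcal B$ be the space of pairs $(\xi,\phi)$, where $\xi\in\mathcal J$ and $\phi$ is an elliptic function with poles only in $E[m]$, such that $\phi-\xi_P$ has order at least $D_-(P)$ at each $P$. Put
\begin{gather*}
 U_v(F)=\Bigl(\xi(F),\ \sum_{n\in\ZZ}F(u+nv_1)\Bigr),\\
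 V_v(F^*)(\xi,\phi)=2\pi i\sum_{-1<h(a)\leq0}\Res_a\,\xi F^*\,du-\int_{u_0}^{u_0+v}\phi F^*\,du ,
\end{gather*}
where the path is a segment at height $-1+\epsilon$. By the Riemann--Roch theorem every $\xi$ occurs, and the pairs with $\xi=0$ form the space $\mathcal B_0$ of elliptic functions with divisor $\geq D_-$, of dimension $\kappa_-$. Fix distinct torsion points $Q_1,\dots,Q_{\kappa_-}$ outside $E[m]$ such that $\sum_jQ_j+\sum_PD_-(P)P\neq0$ in $E$. By Abel's theorem, $\xi$ and the values $\phi(Q_j)$ are coordinates on $\mathcal B$.

\begin{lemma}
\label{lemmaSpan}
Fix $\tau$ and $v$. The vectors $U_v(F)$ span $\mathcal B$, and the forms $V_v(F^*)$ span its dual. If $\kappa_-\leq0$, the functions $z^{-k}F^*$ for one fixed $F^*$ and all $k\geq k_0$ suffice, however large $k_0$ is.
\end{lemma}

\begin{proof}
Let $\lambda$ be a linear form on $\mathcal J$ that annihilates every $\xi(F)$. Choose an admissible $F$ of order exactly $-m$ at each node with $0\leq h(a)<1$. Then
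\[
 0=\lambda\bigl(\xi(z^kF)\bigr)=\sum_{h(a)\geq0}\pi_a(k)z_a^k
\]
for all large $k$, where the $\pi_a$ are polynomials of bounded degree. The $z_a$ are distinct and tend to $0$. If some $\pi_a$ were nonzero, the nonzero terms with the largest $|z_a|$ could not be cancelled. So all $\pi_a$ vanish. For $0\leq h(a)<1$, the expansions of the functions $(z/z_a)^kF$ at $a$ span all truncated expansions at that point. Hence $\lambda=0$. This proves the first assertion for $\kappa_-\leq0$. The same argument with $z^{-k}F^*$, where $F^*$ has order exactly $-m$ at the nodes with $-1<h(a)\leq0$, proves the other assertions in that case.

Let $\kappa_->0$, and suppose that $\lambda(\xi)+\sum_jc_j\phi(Q_j)$ annihilates every $U_v(F)$. Take $F=z^{k+\kappa_-l}\Psi_v$ and let $l\to\infty$. Then $\xi(F)$ grows at most polynomially in $l$. To estimate $\phi$, write $\Psi_v\sim Cz^{k'}\Theta_-$ at $z=\infty$, and note that $z^{\kappa_-l}\Theta_-(z)$ is a constant multiple of $\Theta_-(q_v^lz)$. Shift the index of summation by $l$. At each $Q_j$ we find
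\[
 \phi=C_l\bigl(\phi_{k+k'}+o(1)\bigr),\qquad
 \phi_k=\sum_{n\in\ZZ}(q_v^nz)^k\,\Theta_-(q_v^nz),
\]
where $|C_l|=|q_v|^{-\kappa_-l^2/2+O(l)}$ does not depend on $j$. Hence $\sum_jc_j\phi_k(Q_j)=0$ for every $k$. Now $\phi_k/\Theta_-$ is a nonzero Laurent series in $z$ with exponents congruent to $k$ modulo $\kappa_-$. So the $\phi_k$ span $\mathcal B_0$, and all $c_j$ vanish. Then $\lambda=0$ as before.

Finally, let $(\xi,\phi)$ be annihilated by every $V_v(F^*)$. Choose a coadmissible $F^*$ of order exactly $m$ at each node with $-1<h(a)\leq0$. Using $z^kF^*$ for $k\in\ZZ$, we see that all Fourier coefficients of $\phi F^*$ on the line of height $-1+\epsilon$ vanish. Thus $\phi=0$. Using $(1-z/z_a)^{-j}F^*$ for these nodes and $1\leq j\leq2m$, we get $\xi=0$.
\end{proof}

\begin{lemma}
\label{lemmaContinue}
Let $v,v'$ be a basis of $\Lambda$, and let $x_0$ be a real value of $\tau$ at which both $v$ and $v'$ are positive. Let $F$ be admissible for $v$, and $F^*$ coadmissible for $v'$. Then
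\[
 I(\tau)=V_{v'}(F^*)\bigl(U_v(F)\bigr)
\]
continues across $x_0$. If $\kappa_-=0$, this holds after $F^*$ is multiplied by $e(-ku/v')$, for any sufficiently large $k$.
\end{lemma}

\begin{proof}
After rescaling and a change of basis, we may assume that $v=1$ and $v'=\pm\tau$. The reflection $(u,\tau)\mapsto(-\bar u,-\bar\tau)$, combined with complex conjugation, carries the construction to the one for the reflected divisors and exchanges the two signs. So let $v'=\tau$ and $x_0>0$.

Write $u=x+y\tau$ with $x,y$ real. Then $F$ has period $1$ and its height is $y$, while $F^*$ has period $\tau$ and its height is $-x$. Let $\mathcal Q$ be the quadrant $x,y>-\epsilon$ if $\kappa_-\leq0$. If $\kappa_->0$, let $\mathcal Q$ be the union of this quadrant with the half-plane $x>1-\epsilon$. We claim that
\begin{equation}
\label{eqState}
 I(\tau)=\int_{\partial\mathcal Q}FF^*\,du .
\end{equation}
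If $\kappa_-\leq0$, tile the quadrant by period parallelograms. On their edges $F$ decays with $y$ and $F^*$ decays with $x$. So the integral is $2\pi i$ times the sum of all residues in the quadrant, which by periodicity is $I(\tau)$. If $\kappa_->0$, then $\partial\mathcal Q$ is the boundary of the half-strip $-\epsilon<x<1-\epsilon$, $y>-\epsilon$, plus the line $x=1-\epsilon$ traversed downward. The half-strip gives the residues in the definition of $V_{v'}$. The line, cut into segments of length $\tau$, gives the integral. This proves \eqref{eqState}.

The ratio $\Psi_1/\Psi_\tau$ is a finite product of factors $S(\pm u+\alpha\tau+\beta;\tau)^{\pm1}$ with rational $\alpha,\beta$. Indeed, for $0<\alpha\leq1$ and $0\leq\beta<1$, the numerator of $S(\pm u+\alpha\tau+\beta;\tau)$ is the part of $\Psi_1$ belonging to one point of $E[m]$ and one half-plane, and the denominator is the corresponding part of $\Psi_\tau$. By Proposition \ref{propFaddeev}, $FF^*$ is meromorphic in $(u,\tau)$ for $\tau$ near $x_0$. Moreover,
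\begin{equation}
\label{eqGauss}
 |FF^*|\leq\bigl|\exp(\pi i\kappa_\pm u^2/\tau)\bigr|\,e^{O(|u|)}
\end{equation}
far out along rays of direction $\pi/4$ (upper sign), or $-\pi/4$ and $-3\pi/4$ (lower sign), uniformly for $\tau$ near $x_0$.

Next we locate the poles. For some constant $L$, the poles of all factors of $FF^*$ are points of $\frac1m\Lambda$ in the two cones $x,y\geq-L$ and $x,y\leq L$. The order of $F$ is at least $D_+$ for large $y$, and at least $D_-$ for $y<0$. The order of $F^*$ is at least $-D_+$ for $x<0$, and at least $-D_-$ for large $x$; if $\kappa_->0$, the latter holds for all $x\geq1$. Consequently, with finitely many exceptions, the poles of $FF^*$ in the first cone lie in $\mathcal Q$ and those in the second lie outside $\mathcal Q$.

At $\tau=x_0$ the points of $\frac1m\Lambda$ in the two cones become a discrete set of real numbers. Choose a real $u_1$ outside this set. Let $\mathcal C$ consist of two rays from $u_1$, oriented from top to bottom. The upper ray has direction $\pi/4$. The lower ray has direction $-\pi/4$ if $\kappa_-\leq0$, and $-3\pi/4$ if $\kappa_->0$. For $\tau$ near $x_0$, no pole meets $\mathcal C$, and \eqref{eqGauss} shows that $\int_{\mathcal C}FF^*\,du$ is holomorphic in $\tau$. When $\kappa_-=0$, the decay on the lower ray is supplied by the factor $e(-ku/\tau)$.

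Now restrict $\tau$ to a small closed disc in $\HH$ near $x_0$. Apart from bounded pieces, the region between $\partial\mathcal Q$ and $\mathcal C$ consists of two sectors. By the conditions on orders, $FF^*$ is equal there to the ratio of the functions $\Theta_\pm$ for $v=1$ and $v'=\tau$, times a holomorphic function of size $e^{O(|u|)}$. By the transformation law of $\theta$, estimate \eqref{eqGauss} therefore holds throughout both sectors. The directions in the upper sector run from $\arg\tau$ to $\pi/4$. Those in the lower sector run from $-\pi/4$ to $0$, or from $\arg\tau-\pi$ to $-3\pi/4$. In each case the Gaussian decays, except in the lower sector when $\kappa_-=0$, where $e(-ku/\tau)$ again suffices for large $k$.

We may thus move $\partial\mathcal Q$ to $\mathcal C$, crossing only finitely many poles. Each of their residues is meromorphic in $\tau$ near $x_0$. So $I(\tau)$ agrees on the disc, and hence near $x_0$ in $\HH$, with a function that is meromorphic near $x_0$.
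\end{proof}

This proof is effective. It writes $I(\tau)$ as an integral with explicit tail bounds, plus finitely many residues whose denominators are products of linear functions of $\tau$.

As coordinates on $\mathcal B$ we now take the coefficients of the $\xi_P$ in powers of $2\pi i\eta^2(u-P)$, together with the values $\phi(Q_j)$ if $\kappa_->0$.

\begin{prop}
\label{propQM}
If $F$ is admissible for $v=1$, then every coordinate of $U_1(F)$ lies in $\mathcal E$, and a representation of it can be computed.
\end{prop}

\begin{proof}
Let $M$ be a multiple of $12m$ and of the orders of the $Q_j$. Apart from a power of $\eta^2$, a coordinate is a sum over $n$ of Laurent coefficients of bounded order of $F$ at points $a+n\tau$, with $a$ a torsion point. The $n$th term has order in $q$ growing quadratically with $n$. It involves only a bounded number of factors $1-\zeta$ with $\zeta$ a root of unity, so the denominators are bounded. Its other factors $(1-\zeta q^\alpha)^{\pm1}$ run along a bounded number of arithmetic progressions of exponents. After the powers of $q$ are taken out, they contribute at most $\exp(C/(1-|q|))$, and differentiation adds only powers of $n$ and of $1/(1-|q|)$. The same holds for the conjugate series. So the coordinates are integral series of level $M$, with computable bounds.

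By Lemma \ref{lemmaSpan}, a search finds admissible $F_1,\dots,F_n$ such that the square matrix $U$ with rows $U_1(F_i)$ has nonzero determinant. We show that every such $U$ is quantum modular.

Let $\gamma\in\Gamma(M)$ and $cx+d>0$, and put $v=c\tau+d$. Division by $v$ carries $\Lambda$ to $\ZZ\gamma\tau+\ZZ$. It preserves the labels of the $M$-torsion points and our coordinates. Hence the rows of $U(\gamma\tau)$ are vectors $U_v(F_i')$, with $F_i'$ admissible for $v$.

Consider the graph whose vertices are the primitive vectors of $\Lambda$ that are positive at $\tau=x$, two of them being adjacent when they form a basis. This graph is connected. Indeed, a vertex $c'\tau+d'$ with $|c'|\geq2$ is the sum of its two Farey parents, which have smaller $|c'|$, and one of them is positive at $x$; a vertex with $|c'|=1$ is adjacent to $1$. The graph also contains a triangle $w,w',w+w'$. So there is a walk
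\[
 1=w_0,\ w_1,\ \dots,\ w_{2l}=v
\]
of even length. Put $U_{(0)}=U(\tau)$ and $U_{(2l)}=U(\gamma\tau)$. By Lemma \ref{lemmaSpan}, at each other even $j$ we can choose a nonsingular matrix $U_{(j)}$ whose rows are vectors $U_{w_j}(\cdot)$. At each odd $j$ we then choose a nonsingular matrix $V_{(j)}$ whose columns are forms $V_{w_j}(\cdot)$, with $k$ large if $\kappa_-=0$. By Lemma \ref{lemmaContinue},
\[
 U_{(j+1)}U_{(j-1)}^{-1}=\bigl(U_{(j+1)}V_{(j)}\bigr)\bigl(U_{(j-1)}V_{(j)}\bigr)^{-1}
\]
continues across $x$ for each odd $j$. The product of these matrices is $W_\gamma$.

For $\gamma\tau=\tau/(M\tau+1)$ and all $x>0$, the walk $1,\ \tau,\ M\tau+1$ will do. So $U$ is effective.

Finally, replace $F_1$ by $F_1+jF$. The determinant is an affine function of $j$ that is nonzero at $j=0$. It is therefore nonzero for $j=1$ or $j=2$, and a search finds such a $j$. Then $jU_1(F)$ is the difference of the first rows of two effective quantum modular matrices.
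\end{proof}

\begin{theorem}
\label{thMain}
There is an algorithm with the following input and output. The input consists of single sums $f_1,\dots,f_l$, as in Definition \ref{defSum}, and a polynomial $\Phi$ whose coefficients are $\KK$-linear combinations of rational powers of $q$. The algorithm stops on every input and decides whether
\[
 \Phi(f_1,\dots,f_l)=0 .
\]
In particular, it decides whether a given single sum equals a given quotient of products $(a;q^k)_\infty$ with monomials $a$.
\end{theorem}

\begin{proof}
It suffices to write each single sum as a quotient of two elements of $\mathcal E$. We can then clear denominators and apply Corollary \ref{corZero}.

Let $f=\sum_nt_n$ be the series \eqref{eqSum}. With $z=e(u)$, put
\[
 F_0(z)=\frac{(b_1z;q)_\infty\cdots(b_sz;q)_\infty}
 {(a_1z;q)_\infty\cdots(a_rz;q)_\infty\,\theta(-cz)\,\theta(-z)^{\kappa-1}} .
\]
Then
\begin{equation}
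\label{eqRatio}
 \frac{F_0(qz)}{F_0(z)}=cz^\kappa\,\frac{\prod_i(1-a_iz)}{\prod_j(1-b_jz)} .
\end{equation}
Choose $m>3(r+s+\kappa)$ such that all zeros and poles of the factors of $F_0$ are nodes. Then $F_0$ is a multiplier times $\Psi_1$, for divisors with $\kappa_+=\kappa$ and $\kappa_-=\kappa+r-s$. For large $N$, the functions $F_N(z)=F_0(q^{-N}z)$ and $F_{N+1}(z)=F_0(q^{-N-1}z)$ are admissible.

Put $z=e^\sigma$, and let $\beta\sigma^o$ be the leading term of $F_0(e^\sigma)$. By \eqref{eqRatio}, the coefficient of $\sigma^o$ in $F_0(q^ne^\sigma)$ is $\beta t_n$ for $n\geq0$. At $P=0$ we have the truncated expansions
\[
 \xi(F_N)_0=\sum_{n\geq-N}F_0(q^ne^\sigma),\qquad
 \xi(F_{N+1})_0-\xi(F_N)_0=F_0(q^{-N-1}e^\sigma).
\]
Their coefficients lie in $\mathcal E$, by Proposition \ref{propQM} and because $\eta^{\pm2}\in\mathcal E$.

For $-N\leq n\leq0$, equation \eqref{eqRatio} shows that $F_0(q^ne^\sigma)$ is $F_0(q^{-N-1}e^\sigma)$ times a rational function of $e^\sigma$ over $\KK(q^{1/m})$. All orders of $F_0$ are at most $r+s+\kappa$ in absolute value. So the coefficient of $\sigma^o$ in $F_0(q^ne^\sigma)$ involves only terms of $F_0(q^{-N-1}e^\sigma)$ of degree below $m$. It is therefore a $\KK(q^{1/m})$-linear combination of elements of $\mathcal E$.

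The case $n=0$ shows that $\beta$ is such a combination. Subtracting the terms with $n<0$ from $\xi(F_N)_0$ shows that $\beta f$ is one too. Since $\beta\neq0$, this expresses $f$ as a quotient of elements of $\mathcal E$.
\end{proof}

\section{Discussion and Further Research}
\label{secFuture}

Theorem \ref{thMain} applies to any partition counters whose generating functions are rational expressions in single sums. It decides equalities between such counters, and also equalities between shifted combinations of them, like the companion identities of \cite{Kursungoz}. The substitution $q\mapsto\zeta q$, for a root of unity $\zeta$, turns a single sum into a finite combination of single sums once the index is split into residue classes. So identities asserted only on an arithmetic progression are decidable as well.

The series ${}_dG^s_{k,a}(x;q)$ and ${}_d\overline G^s_{k,a}(x;q)$ of \cite{Kursungoz} are of this kind for every choice of the integer parameters, when $x$ is a monomial at which they are defined. At $x=1$ they are evaluated there by the triple product identity. Our theorem needs no such structure. Any proposed evaluation of these series, or of other one-fold series produced by the same construction, can be settled mechanically.

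The procedure has clear limits. It treats one identity at a time, and does not prove a family such as Gordon's for all $k$ at once. It tests a proposed product, and does not say whether some product exists. We have no bound on its running time, because Lemma \ref{lemmaComplete} does not bound the size of $R$ and $G$. Nor have we implemented it. An explicit bound of this kind would be the first step toward a practical version.

The main open problem is to remove the restriction to one summation. Lemmas \ref{lemmaSturm} and \ref{lemmaComplete} apply to every effective quantum modular matrix. What is missing is Proposition \ref{propQM} for multiple sums, where the quadratic form governing \eqref{eqDecay} may have different signatures in different directions. With that extension, the theorem would cover all series of Andrews--Gordon type. These include the Kanade--Russell identities modulo $9$, which stood for over a decade before the proofs of Mizuno \cite{Mizuno} and Xia \cite{Xia}. Convergent sums \eqref{eqSum} with $\kappa=0$ also remain to be treated.

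Finally, one may ask whether equality is decidable for all linked partition ideals, or for the regular classes of \cite{TT,Bartholdi}. Their $q$-difference equations need not be hypergeometric, and we do not know whether their solutions have any quantum modularity.

\end{document}
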